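\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\CP{{\mathbb C}{\mathbb P}}
\DeclareMathOperator\Symp{Symp}
\DeclareMathOperator\PU{PU}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}

\begin{document}

\title{Compact group actions on symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether a compact Lie group can act on a rational or ruled symplectic four-manifold in a way that does not come from complex geometry. We show that it cannot if it acts trivially on the second homology. Consequently, every nontrivial compact Lie group of Hamiltonian diffeomorphisms of a closed symplectic four-manifold acts by K\"ahler isometries after an invariant deformation of the symplectic form. On the projective plane and on sphere bundles over the sphere no deformation is needed; in particular, every symplectic action of a compact Lie group on the projective plane is linear. With no hypothesis on homology, we reduce the question to finite groups acting on five monotone manifolds.
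\end{abstract}

\maketitle

\section{Introduction}

By an \textbf{action} of a compact Lie group $G$, possibly finite, on a symplectic manifold $(M,\omega)$ we mean a faithful smooth action that preserves $\omega$. The manifold will always be closed, connected, and four dimensional. The action is \textbf{K\"ahler} if some $G$-invariant integrable complex structure is compatible with $\omega$. It is \textbf{standard} if a path of $G$-invariant symplectic forms joins $\omega$ to a form for which the action is K\"ahler, and \textbf{exotic} otherwise. The deformation cannot be omitted in general, even for the trivial group: a blowup of $T^2\times S^2$ carries symplectic forms that are not K\"ahler \cite{CP}.

Hamiltonian actions of the $2$-torus, of the circle, and of $\SO(3)$ are K\"ahler, by the classifications of Delzant \cite{De}, Karshon \cite{Ka}, and Iglesias \cite{Ig}. Much less is known for finite groups. Chen proved linearity on $\CP^2$ for cyclic groups and certain other groups; see \cite{Ch1}. Chiang and Kessler \cite{CK} proved that homologically trivial cyclic actions on $S^2$-bundles over $S^2$ are K\"ahler. Chen, Li, and Wu \cite{CLW} showed that a minimal action of a finite group on a rational manifold with $b_2\geq3$ is monotone or preserves a conic bundle. Lindsay and Zhang \cite{LiZ} studied finite groups on irrational ruled manifolds. The last two papers both note that the classification is incomplete even in the simplest rational cases.

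Let $M_k$ be the blowup of $\CP^2$ at $k$ points, and let $L,E_1,\ldots,E_k$ be the usual basis of $H_2(M_k)$. Write $\omega_{\lambda;\delta_1,\ldots,\delta_k}$ for a blowup form that gives these classes the areas $2\pi\lambda,2\pi\delta_1,\ldots,2\pi\delta_k$. For $k\geq3$, every symplectic form on $M_k$ is diffeomorphic to such a form with a unique \textbf{reduced} vector, meaning that
$$\delta_1\geq\ldots\geq\delta_k\quad\text{and}\quad\delta_1+\delta_2+\delta_3\leq\lambda;$$
see \cite{KK}. For a reduced vector, put
$$a=\lambda-\delta_2,\qquad b=\lambda-\delta_1,\qquad\delta=\lambda-\delta_1-\delta_2 .$$
The main theorem of Karshon, Kessler, and Pinsonnault \cite{KKP} says that an action on $M_k$ that is trivial on $H_2(M_k)$ arises, through equivariant blowups of sizes $\delta,\delta_3,\ldots,\delta_k$, from some action on $(S^2\times S^2,a\omega_{S^2}\oplus b\omega_{S^2})$. For a general compact group, it leaves open what that last action can be. We determine it, and we treat the projective plane as well:

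\begin{Theorem}\label{minimal}
Every action of a compact Lie group on $\CP^2$, or on an $S^2$-bundle over $S^2$, is K\"ahler. In particular, every compact Lie subgroup of $\Symp(\CP^2,\omega_{FS})$ is conjugate in this group to a subgroup of $\PU(3)$.
\end{Theorem}

A manifold is \textbf{rational or ruled} if it is obtained by blowups from $\CP^2$ or from an $S^2$-bundle over a surface. Our main result applies to all such manifolds and to all compact groups:

\begin{Theorem}\label{main}
Let a compact Lie group $G$ act on a rational or ruled symplectic four-manifold $(M,\omega)$. If $G$ acts trivially on $H_2(M)$, or if $\dim G>0$, then the action is standard.

More precisely, suppose that the action is exotic. Then $M=M_k$ with $k\geq4$, the reduced vector of $\omega$ satisfies $\delta_1=\delta_2=\delta_3=\delta_4=\lambda/3$, and $G$ is finite. Moreover, the action arises through equivariant blowups from an action on a monotone $M_j$, with $4\leq j\leq8$, that is faithful on $H_2(M_j)$ and for which $H_2(M_j)^G$ has rank one.
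\end{Theorem}

One would like to know that there are no exotic actions at all. We do not settle this: the actions on the five monotone manifolds in the last sentence of the theorem remain open.

Let $a\geq b>0$. For each integer $0\leq\ell<a/b$, the manifold $(S^2\times S^2,a\omega_{S^2}\oplus b\omega_{S^2})$ is symplectomorphic to the Hirzebruch surface $\mathbb F_{2\ell}$ with a K\"ahler form of maximal symmetry. Let $G_\ell$ be its group of K\"ahler isometries. Thus $G_\ell\cong S^1\times\SO(3)$ for $\ell>0$, and $G_0$ is $\SO(3)\times\SO(3)$, extended by the exchange of the factors if $a=b$; see \cite{AM}. The theorems have the following consequences.
\begin{enumerate}
\item On any closed symplectic four-manifold, every action of a nontrivial compact Lie group by Hamiltonian diffeomorphisms is standard.
\item Every compact Lie subgroup of $\Symp(S^2\times S^2,a\omega_{S^2}\oplus b\omega_{S^2})$ is conjugate into some $G_\ell$. There are exactly $\lceil a/b\rceil$ conjugacy classes of maximal compact Lie subgroups.
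\item For $k\geq3$ and a reduced vector, every action on $(M_k,\omega_{\lambda;\delta_1,\ldots,\delta_k})$ that is trivial on homology arises from the action of a closed subgroup of some $G_\ell$, $0\leq\ell<a/b$, through equivariant blowups of sizes $\delta,\delta_3,\ldots,\delta_k$.
\end{enumerate}
The exotic involutions of \cite{LiZ} do not contradict Theorem~\ref{main}. They fail to be holomorphic for a product complex structure, whereas we are free to choose the complex structure.

Several ideas below have precedents. Blowing down the exceptional spheres of least area follows \cite{Pi,KKP,CLW}. Resolving the quotient of a symplectic action was proposed by Chen \cite{Ch2}. Almost complex structures adapted to a fibration are used by Gompf \cite{Go} and by Siebert and Tian \cite{ST}. Making a three-sheeted curve algebraic by changing the complex structure of the base is in the spirit of Orevkov \cite{Or}.

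\section{Holomorphic tools}

An almost complex structure is \textbf{tame} if some symplectic form tames it. Almost complex structures, forms, and the subsets called $D$ and $P$ are always $G$-invariant, and auxiliary choices are made invariant by averaging. We write $K$ for the canonical class and identify $H_2$ with $H^2$.

A \textbf{pair} $(M,J,D)$ consists of a tame structure $J$ and a union $D$ of finitely many points and embedded $J$-holomorphic curves, with only transverse double points. A \textbf{deformation} of the pair is a smooth path of tame structures for which $D$ stays holomorphic. The pair is \textbf{standard} if it deforms to a pair whose structure is integrable. The forms that tame a given $J$ form a convex set, and a tame complex surface is K\"ahler \cite{LZ1}. So the action on $(M,\omega)$ is standard if and only if $(M,J,\emptyset)$ is standard for one, hence every, $\omega$-tamed $J$.

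If a real endomorphism $A$ has no real eigenvalue, let $j(A)$ be the complex structure that equals $\pm i$ on the generalized eigenspaces of $A$ with $\pm\operatorname{Im}>0$. The \textbf{interpolation} between $J_0$ and $J_1$ is $j((1-t)J_0+tJ_1)$, where $t$ is a constant or a cutoff function \cite{Go}. It is defined if $J_0$ and $J_1$ are close. It is also defined if they preserve a common plane and give the same orientations to the plane and to the quotient. It preserves every subspace that $J_0$ and $J_1$ both preserve.

\begin{Lemma}\label{integrable}
\begin{enumerate}
\item[(a)] Every pair has a $C^0$-small deformation that makes $J$ integrable near $D$.
\item[(b)] Let $J$ be integrable near a finite set $P$, and take an invariant finite family of embedded $J$-holomorphic curves that meet each other only in $P$. Then $J$ can be made integrable near these curves by a $C^0$-small deformation that keeps them holomorphic and is supported close to them and away from $P$.
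\item[(c)] If a deformation joins two structures that are integrable near $D$, then so does a deformation that is integrable near $D$ at all times.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $p$ be an isolated or double point of $D$. Consider the germs $\chi\colon(M,p)\to(T_pM,0)$ that are equivariant for the stabilizer, have derivative the identity, and take each branch of $D$ into its tangent line. They form a nonempty convex set, which contains a holomorphic germ if $J$ is integrable near $p$. Interpolating between $J$ and $\chi^*J_p$ in a tiny ball makes $J$ integrable near $p$. This reduces (a) to (b).

For (b), let $C$ be one of the curves. At each point of $P\cap C$ take a holomorphic chart in which $C$ is a line and its stabilizer is unitary. Use a Hermitian metric that is flat in these charts to identify a neighbourhood of $C$ with a disc bundle in its normal bundle. Let $J^\tau$ be the pullback of $J$ under multiplication by $\tau\in(0,1]$. Because $C$ is holomorphic, this family extends smoothly to $\tau=0$, and $J^0$ is given by a real linear Cauchy--Riemann operator on the normal bundle. The complex linear part of this operator gives an integrable structure $J'$. The structures $J^\tau$ and $J'$ agree with $J$ along $C$ and near $P$. Interpolating between $J$ and $J'$ in a thin neighbourhood of $C$ proves (b).

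For (c), perform both steps smoothly in the parameter $t$, with $\chi$ holomorphic for $t=0,1$. For these two values the first step changes nothing, every $J^\tau$ is integrable, and $J'=J^0$. So the structures $J^\tau$, cut off in the same way, join the ends of the new path to the ends of the old one.
\end{proof}

\begin{Lemma}\label{tame}
Let $f\colon(M',J')\to(M,J)$ be a surjective pseudoholomorphic map of closed four-manifolds. Suppose that $f$ is a covering outside a compact complex analytic set $D\subset M$ of dimension $\leq1$, and that the structures are integrable near $D$ and $f^{-1}(D)$. Then $J$ is tame if and only if $J'$ is tame.
\end{Lemma}

\begin{proof}
By Sullivan's theorem \cite{Su}, a structure is tame if and only if every exact positive $(1,1)$-current vanishes.

Let $J$ be tame and let $T'$ be such a current on $M'$. Then $f_*T'=0$. So $T'$ is supported in $f^{-1}(D)$, and it is a combination of curves that $f$ contracts. These have a negative definite intersection matrix, so $T'=0$.

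Let $J'$ be tame and let $T$ be such a current on $M$. Near $D$, locally $T=dd^cu$ with $u$ plurisubharmonic. The currents $dd^c(u\circ f)$ and the pullback by the covering define a closed positive current $f^*T$. Patching the local potentials shows that $T$ differs from a current that is smooth near $D$ by $dd^c$ of a function supported near $D$. Hence $[f^*T]=f^*[T]=0$. So $f^*T=0$, and $(\deg f)\,T=f_*f^*T=0$.
\end{proof}

Thus blowups, blowdowns, and branched coverings that take place where $J$ is integrable preserve tameness. They also preserve standardness:

\begin{Proposition}\label{transfer}
Let $N$ be a finite normal subgroup of $G$. Let $(M,J,D)$ be a pair for $G$ and $(M',J',D')$ a pair for $G/N$, integrable near $D$ and $D'$. Suppose that $N$ acts freely on $M\smallsetminus D$ and that there is an equivariant isomorphism $(M\smallsetminus D)/N\cong M'\smallsetminus D'$ that extends meromorphically over $D$. Then one pair is standard if and only if the other is.
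\end{Proposition}

\begin{proof}
Repeatedly blow up invariant finite subsets of $D$ and of its preimages, to get a manifold $\hat M$ on which the map to $M'$ is everywhere defined. The minimal resolution $\hat M'$ of $\hat M/N$ is an iterated blowup of $M'$ over $D'$. The covering $M\smallsetminus D\to M'\smallsetminus D'$ extends to a normal branched covering of $\hat M'$, whose minimal resolution is an iterated blowup of $M$ over $D$. So each pair is obtained from the other by operations of the following kinds:
\begin{itemize}
\item blowing up points of the divisor, or contracting $(-1)$-curves in it;
\item dividing by $N$, or passing to a covering branched along the divisor, and then resolving minimally.
\end{itemize}

Suppose that one pair is standard. By Lemma~\ref{integrable}(c), it has a deformation $J_t$ to an integrable structure that is integrable near the divisor throughout. Near each point of the divisor there are $J_t$-holomorphic coordinates, smooth in $t$, in which the divisor and the stabilizer are linear. Hence the operations can be performed smoothly in $t$; for contractions, this is the stability of exceptional curves \cite{Ko}. We obtain a smooth family of pairs, tame by Lemma~\ref{tame}, that starts at the other pair and ends at an integrable one. An equivariant trivialization over $[0,1]$ turns it into a deformation.
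\end{proof}

If $J$ is integrable near a curve $D$ with worse singularities, we call $(M,J,D)$ standard when an equivariant embedded resolution of it is standard. By the proposition, the choice of resolution is irrelevant. A deformation that is constant near the bad points lifts to the resolution.

\begin{Corollary}\label{blowup}
An equivariant symplectic blowup of a standard action is standard.
\end{Corollary}

\begin{proof}
Choose a compatible $J$ that is the usual structure on the balls that are to be removed. The symplectic blowup is the complex blowup at their centres, with a compatible form \cite[\S7.1]{MS}. Apply Proposition~\ref{transfer}, taking for $D$ the set of centres.
\end{proof}

A class is \textbf{nef} if it meets every $J$-holomorphic curve non-negatively. Call $F$ a \textbf{fibre class} in either of two cases: $M$ is irrational ruled and $F$ is the class of the ruling; or $M$ is rational and $F$ is a nef integral class with $F^2=0$ and $K\cdot F=-2$.

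\begin{Lemma}\label{fibration}
Let $J$ be tame. The $J$-holomorphic curves in a fibre class $F$ are the fibres of a map $\pi\colon M\to B$ onto a closed surface. Finitely many fibres are trees of embedded spheres that cross normally, and elsewhere $\pi$ is a smooth $S^2$-bundle. If $J$ is integrable near a fibre, then $\pi$ is holomorphic near that fibre, for a complex structure on a disc in $B$.
\end{Lemma}

\begin{proof}
In the rational case, $K-F$ is not represented by a curve, because $(K-F)\cdot F<0$. By Seiberg--Witten wall crossing, a curve in the class $F$ passes through every point. Its components are orthogonal to $F$. A component through a generic point has non-negative square, so its class is a multiple of $F$. By adjunction it is an embedded sphere in the class $F$.

The first two assertions are now \cite[Theorems 1.2 and 1.3]{Zh} and \cite[Theorem 1.5]{LZ3}, together with automatic transversality. For the last one, contract the fibre to a smooth rational curve of square zero. Such a curve moves in a holomorphic fibration of a neighbourhood \cite{Ko}, whose members must be fibres of $\pi$.
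\end{proof}

A fibre class remains one under any deformation that keeps one fibre holomorphic.

\begin{Lemma}\label{compare}
Let $G$ preserve $F$, and let $\pi$ be holomorphic near an invariant finite set of fibres that includes the singular ones. Let $I$ be an almost complex structure that equals $J$ near these fibres, makes $D$ and all the fibres holomorphic, and orients $M$ and the fibres as $J$ does. Then the interpolation between $J$ and $I$ is a deformation.
\end{Lemma}

\begin{proof}
Let $\omega$ tame $J$, and let $\sigma$ be an area form on $B$. For each structure $J_t$ of the interpolation, $\pi^*\sigma(v,J_tv)\geq0$. If this vanishes and $v\neq0$, then $v$ is tangent to a fibre or lies where $J_t=J$, so $\omega(v,J_tv)>0$. By compactness, $\omega+c\,\pi^*\sigma$ tames every $J_t$ for large $c$.
\end{proof}

\begin{Proposition}\label{ruled}
Let $G$ preserve a fibre class, and let $D$ consist of fibres and at most two disjoint sections. Then $(M,J,D)$ is standard.
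\end{Proposition}

\begin{proof}
By Lemma~\ref{integrable} we may assume that $J$ is integrable near the singular fibres. Extend the complex structure near the critical values to an invariant one on $B$. Over a disc of regular values, with coordinate $z$, choose a smooth trivialization with a coordinate $w\in\CP^1$ that is holomorphic on each fibre and constant on the sections in $D$.

Consider the structures whose $(0,1)$-vectors are spanned by $\partial_{\bar w}$ and $\partial_{\bar z}+\xi$, where $\xi$ is a smooth vertical field that is holomorphic on each fibre and vanishes on those sections. They are integrable. They form an affine space that does not depend on the trivialization. Near the singular fibres, $J$ is one of them. So a partition of unity on $B$, followed by averaging over $G$, gives an integrable structure $I$ to which Lemma~\ref{compare} applies.
\end{proof}

Write $G^\circ$ for the identity component of $G$.

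\begin{Lemma}\label{toric}
If $M$ is rational and $G^\circ$ is a $2$-torus, then the action is K\"ahler.
\end{Lemma}

\begin{proof}
Identify $M$ with the K\"ahler model \cite{De} for $T=G^\circ$. Let $\hat G$ be the group of K\"ahler isometries that normalize $T$; it realizes every lattice symmetry of the momentum polygon. The symplectomorphisms that commute with $T$ are the time one maps of the smooth functions of the momentum map \cite[\S7]{LT}. Modulo $T$ they form a real vector space $V$, namely, smooth functions modulo affine ones. So the normalizer of $T$ in $\Symp(M)$, modulo $T$, is $V\rtimes(\hat G/T)$. Averaging a cocycle conjugates its finite subgroup $G/T$ into $\hat G/T$.
\end{proof}

\begin{Proposition}\label{hexagon}
Let $(M_3,J,D)$ be a pair in which $D$ is a cycle of six $(-1)$-spheres. If $G^\circ$ is not a $2$-torus, then the pair is standard.
\end{Proposition}

\begin{proof}
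The sides $D_1,\ldots,D_6$ span $H_2(M_3;\Q)$. The sums $D_i+D_{i+1}$ give three fibre classes, and for each of them $D$ consists of two fibres and two disjoint sections. Let $A\subset G$ be the subgroup that preserves every side, so that $\Gamma=G/A$ is a group of symmetries of a hexagon. If $|\Gamma|$ is prime to $3$, then $G$ preserves one of the three classes, and Proposition~\ref{ruled} applies. So assume that $\Gamma$ contains the rotation $g$ of order three.

We first reduce to the case $A=1$. By Proposition~\ref{ruled}, the pair is standard for $A$. Contracting alternate sides shows that the resulting complex surface is the toric blowup of $\CP^2$ at three points, and $A$ lies in its torus. The weights of a circle in this torus along three alternate sides add up to zero, so $g$ cannot normalize such a circle. Hence $A$ is finite.

Make $J$ integrable near $D$. The minimal resolution of $M_3/A$, with its cycle of spheres, is diffeomorphic to a toric surface with its boundary. The group $\Gamma$ permutes the spheres and preserves their self-intersections, so it acts on the fan by lattice automorphisms. Because $g\in\Gamma$, the lattice is hexagonal for an invariant inner product, and its six shortest vectors span a second invariant fan. The two fans have a common invariant smooth refinement. So equivariant blowups of nodes and contractions of sides lead to a hexagon of $(-1)$-spheres with an action of $\Gamma$. By Proposition~\ref{transfer} we may assume that $G=\Gamma$.

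Now $g$ has no fixed point on $D$, and every curve meets $D$, so its fixed points are isolated. Its Lefschetz number is $3$. The $2$-group $G/\langle g\rangle$ therefore fixes one of the three fixed points of $g$; call it $p$. Make $J$ integrable near $p$, and then near $D$ and the three fibres through $p$. Blow up $p$, and contract the proper transforms of these fibres, which are disjoint $(-1)$-spheres, to points $q_1,q_2,q_3$. The new manifold has $b_2=2$. The sides become spheres of square zero, in two fibre classes that meet once. The two fibrations identify the manifold with a product $B_1\times B_2$, and the sides become the fibres through the points $q_i$. The exceptional curve over $p$ becomes a section $C$ of both fibrations that passes through the points $q_i$.

Transport the complex structure of $C$ to $B_1$ and to $B_2$, and let $I$ be the product structure. It is invariant, and it makes $C$ and both rulings holomorphic. It equals $J$ near each $q_i$, because both projections are $J$-holomorphic there. A product of area forms tames the interpolation between $J$ and $I$. This deformation lifts to the blowup at the points $q_i$, and Proposition~\ref{transfer} completes the proof.
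\end{proof}

\section{Proof of Theorem \ref{minimal}}

Let $M$ be an $S^2$-bundle over $S^2$, and let $J$ be $\omega$-tamed. Either $M=S^2\times S^2$ has two rulings by $J$-holomorphic spheres, or it has a ruling with a section $C$ that is the only curve of negative square \cite{Gr,AM}.

In the first case, $M=B_1\times B_2$ and $G$ acts on $B_1\sqcup B_2$. There is an invariant product form in the class $[\omega]$, and it is K\"ahler for an invariant product complex structure. It also tames $J$, so the equivariant Moser argument identifies it with $\omega$.

In the second case, $G$ preserves $C$ and the fibre class $F$. The proof of Proposition~\ref{ruled} gives a deformation $J_t$, ending at an integrable structure, for which $C$ and the fibres stay holomorphic. The curve cone of $J_t$ is spanned by $C$ and $F$, so $[\omega]$ is positive on it. Li and Zhang \cite{LZ2} proved that, for every tame structure on such a bundle, a class of positive square that is positive on the curve cone contains a compatible symplectic form. Average these forms over $G$, and patch them by a partition of unity in $t$. This joins $\omega$ to a K\"ahler form through invariant symplectic forms in the class $[\omega]$, and Moser's argument applies again.

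\bigskip

For the rest of this section, $M=\CP^2$. Call an action \textbf{linear} if it is conjugate in $\Symp(M)$ to a subgroup of $\PU(3)$. A standard action is linear. Indeed, the complex surface at the end of the deformation has $b_2=1$ and $c_1>0$, so it is $\CP^2$; the group preserves a Fubini--Study form on it; and after rescaling, all the forms in the path are cohomologous.

\begin{Lemma}\label{fixed}
An action with a fixed point is linear.
\end{Lemma}

\begin{proof}
Make $J$ integrable near the point and blow it up. The lines through the point give an invariant fibre class, and the exceptional curve is a section. Apply Propositions~\ref{ruled} and~\ref{transfer}.
\end{proof}

By the Lefschetz theorem, each element of finite order has a fixed point, so it is linear. Either it has three isolated fixed points, or it is a \textbf{reflection}, which fixes a line, its \textbf{mirror}, and one more point, its \textbf{centre}. Every involution is a reflection.

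\begin{Lemma}\label{groups}
If the action is not linear, then $G$ is finite and has a normal subgroup $R$ that is isomorphic to $\Z_3^2\rtimes\{\pm1\}$, $A_5$, $\PSL_2(7)$, or $A_6$. In the last three cases $G=R$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{toric}, $G^\circ$ is not a $2$-torus. By \cite{Wi}, and also by \cite{HL} for finite groups, $G$ is abstractly isomorphic to a closed subgroup of $\PU(3)$. If it has no nontrivial closed abelian normal subgroup, then it is $A_5$, $\PSL_2(7)$, $A_6$, $\SO(3)$, or $\PU(3)$, by the classical list of these subgroups (see \cite{Bl} for the finite ones). Actions of $\SO(3)$ on $\CP^2$ are linear \cite{Ig}. An action of $\PU(3)$ is transitive with stabilizer $U(2)$, hence linear.

Otherwise $G$ has a minimal normal subgroup $N$ that is a finite elementary abelian $p$-group. Suppose that $N$ has a fixed point. By Lemma~\ref{fixed}, its fixed set is a point and a line, or three points. In the first case $G$ has a fixed point. In the second case, make $J$ integrable near the three points. A line through all three would be fixed pointwise by $N$, so the lines that join them form a triangle. Blowing up its vertices gives a hexagon, and Propositions~\ref{hexagon} and~\ref{transfer} apply. In both cases the action is linear.

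So $N$ has no fixed point. Then $p=3$, and a nontrivial $g\in N$ has three fixed points, which $N$ permutes transitively. An element of the centralizer of $N$ that fixes one of them fixes all three, with the same weights at each. By Lemma~\ref{fixed}, such an element lies in $\langle g\rangle$. Hence $N\cong\Z_3^2$ is its own centralizer, and $G/N\subset\GL_2(\mathbb F_3)$. This subgroup is irreducible, by the minimality of $N$. It contains $-1$; otherwise it would meet $\SL_2(\mathbb F_3)$ in a group of order $1$ or $3$ and would be reducible. Let $R$ be the preimage of $\{\pm1\}$.
\end{proof}

It remains to show that the action is standard when $G$ and $R$ are as in Lemma~\ref{groups}. Let $\Sigma$ be the set of points with nontrivial stabilizer in $R$. Mirrors are holomorphic for every invariant structure, so by Lemma~\ref{integrable} we may assume that $J$ is integrable near $\Sigma$. Let $Y$ be the minimal resolution of $M/R$. It carries a tame $G/R$-invariant structure, which we also call $J$. Let $X_i$ be its exceptional curves, and let $\Delta\subset Y$ be the proper transform of the image of the mirrors. We write $[a_1,a_2,\ldots]$ for a chain of spheres with self-intersections $-a_1,-a_2,\ldots$.

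\begin{Lemma}\label{table}
The curve $\Delta$ is irreducible and rational. The following table lists the number $n$ of mirrors, the chains formed by the curves $X_i$, and the singular points of $\Delta$, each of which has the form $v^2=u^m$.
$$
\begin{array}{c|c|c|l|l|c}
R&|R|&n&\text{chains}&m&d\\ \hline
\Z_3^2\rtimes\{\pm1\}&18&9&[\underline2]&3,3,3,3&3\\
A_5&60&15&[3,\underline2],\ [2,2]&2,3,5&6\\
\PSL_2(7)&168&21&[3,\underline2,2],\ [2,2],\ [2]^*&3,4&12\\
A_6&360&45&[\underline3,2],\ [2]^*&3,3,4,5&12
\end{array}
$$
The curve $\Delta$ meets the starred curve once, transversally, and misses the other curves $X_i$. (The underlining and the last column will be used below.)
\end{Lemma}

\begin{proof}
In each group, an element of order $>2$ is conjugate to a different power of itself, so it is not a reflection. Its eigenvalues are therefore $(1,\zeta,\zeta^{-1})$ if its order is $3$, $4$, or $5$. They are $(\zeta,\zeta^2,\zeta^4)$ if its order is $7$, since it is then conjugate to its square. The $n$ involutions are all conjugate, so $\Delta$ is the image of a single mirror.

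A subgroup of $R$ that is neither cyclic nor dihedral contains $A_4$, $\Z_7\rtimes\Z_3$, or $\Z_3^2$. None of these has a fixed point: the first two do not embed in $U(2)$, and the third would contain a reflection of order $3$. So all stabilizers are cyclic or dihedral. A dihedral stabilizer of order $2m$, $m\geq2$, acts by its reflection representation. It gives a smooth point of $M/R$ at which $\Delta$ is $v^2=u^m$.

The stabilizer of the centre of an involution is the centralizer of the involution. In the first row this is $\Z_2$, which gives the chain $[2]$. In the second row it is $\Z_2^2$, which gives $m=2$. In the other two rows it is dihedral of order $8$.

Every other point of $\Sigma$ is a generic point of a mirror, or is one of the three fixed points of a cyclic subgroup of order $m\geq3$. Up to conjugacy, these subgroups have orders $3,3,3,3$ in the first row, $3,5$ in the second, $3,4,7$ in the third, and $3,3,4,5$ in the fourth. There are three possibilities for the normalizer.
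\begin{itemize}
\item For $m=3$ in the first and last rows, it is $\Z_3^2\rtimes\{\pm1\}$. The three points form one orbit, with dihedral stabilizer.
\item For $m=7$, it is $\Z_7\rtimes\Z_3$. The three points form one orbit, with weights $(\zeta,\zeta^3)$. This gives $[3,2,2]$.
\item Otherwise it is dihedral of order $2m$. It fixes one of the points and exchanges the other two, which have cyclic stabilizer and weights $(\zeta,\zeta^2)$. For $m=3,4,5$ these give $[2,2]$, $[2]^*$, $[3,2]$, respectively. \qedhere
\end{itemize}
\end{proof}

Let $X$ be the underlined curve and $X^*$ the starred one. Let $H\in H_2(Y;\Q)$ be the class that is orthogonal to all the $X_i$ and pulls back to the class of a line; thus $H^2=1/|R|$. Define $F=dH-\sum c_iX_i$ by requiring that $F\cdot X=1$ and that $F$ be orthogonal to the other $X_i$.

\begin{Lemma}\label{pencil}
The manifold $Y$ is rational, $F$ is an invariant fibre class, and $F\cdot\Delta=3$. Each neighbour $[\mu]$ of $X$ in its chain lies in a singular fibre, which is $[3,1,2,2]$ if $\mu=3$ and is $[2,1,2]$, ending in $X^*$, if $\mu=2$. There are no other singular fibres.
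\end{Lemma}

\begin{proof}
By the Hurwitz formula and adjunction,
$$-K=3H+\tfrac12\Delta+\sum e_iX_i,\qquad e_i\geq0,$$
and $2nH$ is the sum of $\Delta$ and a non-negative combination of the $X_i$. So $K$ has negative area. Since $b_1(Y)=0$, the manifold $Y$ is rational \cite{Liu}. Also $b_2(Y)=1+\#\{X_i\}\leq7$, so $K^2>0$.

In the four rows, the coefficients $(c,e)$ of $X$ are $(\frac12,0)$, $(\frac35,\frac15)$, $(\frac67,\frac27)$, $(\frac25,\frac25)$. In each case
$$F^2=\frac{d^2}{|R|}-c=0,\qquad F\cdot\Delta=\frac{2nd}{|R|}=3,\qquad -K\cdot F=\frac{3d}{|R|}+\frac32+e=2 .$$
In the first row $Y$ is diffeomorphic to $S^2\times S^2$, because it has $b_2=2$ and contains a $(-2)$-sphere; so $F^2=0$ and $F\cdot X=1$ force $F$ to be integral. In the other rows, number the first chain $X_1,X_2,\ldots$ from the left, and put $Q=-2K-\Delta$. Then $F$ is the integral class
$$Q-X_1-X_2,\qquad 2Q-2X_1-2X_2-X_3-X^*,\qquad 2Q-2X_1-X_2-X^*,$$
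respectively.

To see that $F$ is nef, let $C$ be an irreducible curve other than $\Delta$ and the $X_i$. Then $H\cdot C>0$, so $K\cdot C<0$. If $C^2\geq0$, then $F\cdot C\geq0$ by the light cone lemma. Otherwise $C^2=K\cdot C=-1$, by adjunction. With $x=F\cdot C$, the Gram determinant of $K,F,C$ is $4+4x-K^2x^2$. It is non-negative, because $b^+(Y)=1$ and $K^2>0$. Hence $x\geq0$.

The curves $X_i$ other than $X$ lie in singular fibres. Their number is $b_2(Y)-2$, which is also the number of components of singular fibres minus the number of singular fibres. So each singular fibre consists of some of these curves and a single $(-1)$-curve. That curve has multiplicity $\geq2$ and meets at most two other components. Since $F\cdot X=1$, the fibre contains exactly one neighbour $[\mu]$ of $X$, and the rest of it must be as stated.
\end{proof}

The $(-1)$-curve in each singular fibre has multiplicity $\mu$. Call a fibre \textbf{special} if it is singular or passes through a singular point of $\Delta$. By Lemma~\ref{integrable}(b), we may make $J$ integrable near the special fibres without changing it near $\Delta$ and the $X_i$. This small deformation lifts to $M$.

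The normalization of $\Delta$ is a sphere, and by positivity of intersections it is a three-sheeted branched covering of $B=S^2$. So its total branching is $4$. Each singular point with $m$ odd contributes at least $1$. In a singular fibre, $\Delta$ has intersection number one with the $(-1)$-curve, so the fibre contributes at least $\mu-1$. In every row these contributions already add up to $4$. We conclude the following.
\begin{itemize}
\item The curve $\Delta$ is transverse to every non-special fibre.
\item Near a fibre $\{z=0\}$ through a singular point of $\Delta$, two sheets come together, with $(w_1-w_2)^2$ vanishing to order $m$ in $z$, and the third sheet stays apart.
\item In a singular fibre, $\Delta$ avoids the nodes. Contract the fibre onto the neighbour of $X$. In coordinates $(z,w)$ with $X=\{w=\infty\}$, the $(-1)$-curve is the exceptional curve of a blowup with weights $(\mu,1)$. So, to leading order, the three sheets are a nonzero multiple of $z^{1/3}(1,\zeta,\zeta^2)$ with $\zeta=e^{2\pi i/3}$, or of $z^{1/2}(1,-1,0)$.
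\end{itemize}

A non-special fibre, with its point on $X$ removed, is a complex affine line that contains three points of $\Delta$. Take their barycentre as the origin. The orderings of the three points form an $S_3$-covering of the set of non-special values, which we complete to a branched covering $\bar S\to B$. It is connected, because the monodromy is transitive and contains a transposition.

Let $V\subset\C^3$ be the plane $w_1+w_2+w_3=0$, and let $U\subset\PP(V)$ be the thrice punctured sphere on which the $w_i$ are distinct. The ordered triple defines a smooth map
$$\phi\colon\bar S\to\PP(V),$$
which is $S_3$-equivariant, $G/R$-invariant, and holomorphic near the points over the special values. By the list above, $S=\phi^{-1}(U)$ is obtained from $\bar S$ by removing the points over those fibres that contain singular points of $\Delta$. If there are $s$ such fibres, then
$$\deg\phi=\sum m,\qquad-\chi(S)=6\Big(s-2+\sum\big(1-\tfrac1\mu\big)\Big).$$
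In the four rows, both numbers equal $12$, $10$, $7$, $15$. Thus
\begin{equation}\label{extremal}
\chi(S)=\deg\phi\cdot\chi(U).
\end{equation}

\begin{Lemma}\label{homotopy}
There is an equivariant homotopy $\phi_t\colon S\to U$, constant near the punctures, from $\phi$ to an orientation preserving covering map $\phi_1$.
\end{Lemma}

\begin{proof}
Remove small discs around the punctures of $U$, and their preimages in $S$, and double. We get a map of closed surfaces that satisfies \eqref{extremal}. By Edmonds' theorem \cite{Ed}, a map of nonzero degree between closed oriented surfaces is homotopic to a pinch followed by a branched covering. By \eqref{extremal} there is no pinching and no branching. So $\phi$ is injective on $\pi_1(S)$.

Let $S'\to U$ be the covering that corresponds to the image of $\pi_1(S)$. The lift $S\to S'$ of $\phi$ is a proper homotopy equivalence of positive degree. So the covering is finite and $\chi(S')=\chi(S)$. By \eqref{extremal} the lift has degree one, so it is a diffeomorphism near the punctures.

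Let $\Pi$ be the Fuchsian group of all lifts to the universal cover $\tilde S$ of the transformations of $S$ given by $G/R\times S_3$. The lift $\tilde\phi\colon\tilde S\to\tilde U=\HH$ is equivariant for a homomorphism $\rho\colon\Pi\to\PSL_2(\Z)$. Its kernel is a finite normal subgroup of $\Pi$, hence trivial. By the previous paragraph, $\rho$ is an isomorphism onto a subgroup of finite index that matches the cusps, with their orientations. By Nielsen's theorem for Fuchsian groups \cite{ZVC}, such an isomorphism is induced by an orientation preserving equivariant diffeomorphism $\tilde S\to\HH$. After an equivariant isotopy, this diffeomorphism agrees with $\tilde\phi$ near the cusps. Join the two maps along hyperbolic geodesics.
\end{proof}

We can now finish the proof. Let $W\to\PP(V)$ be the line bundle $\mathcal O(1)$, compactified by a section at infinity. The coordinates $w_i$ give three more sections, and the four sections are disjoint over $U$. Put $Z_t=\phi_t^*W$; this is a sphere bundle over $\bar S$, with four sections and an action of $G/R\times S_3$.

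Away from the special fibres, $Z_0$ is the pullback of $Y$ to $\bar S$, and its four sections are the preimage of $\Delta\cup X$. Near the special fibres this identification is meromorphic for the natural complex structure of $\phi^*W$. So $J$ induces a structure $J_0$ on $Z_0$, which is tame by Lemma~\ref{tame}. Let $D_0\subset Z_0$ be the union of the four sections and the special fibres.

Give $\bar S$ the complex structure for which $\phi_1$ is holomorphic; near the punctures it is the old one. Then $Z_1$ is a complex surface on which the group acts holomorphically, and the four sections are complex curves. The family $Z_t$ gives an equivariant diffeomorphism $Z_0\to Z_1$ over $\bar S$ that matches the sections and is the identity near the fibres over the punctures. Pull back the complex structure of $Z_1$ and apply Lemma~\ref{compare}. We get a deformation of $(Z_0,J_0,D_0)$ to an integrable structure. It is constant near the fibres over the punctures, which contain all the bad points of $D_0$.

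By Proposition~\ref{transfer} with $N=S_3$, the pair formed by $Y$ and the union of $\Delta$, $X$, and the special fibres is standard. By the same proposition with $N=R$, the action of $G$ on $\CP^2$ is standard. This proves Theorem~\ref{minimal}. \qed

\section{Proof of Theorem \ref{main}}

Let $J$ be $\omega$-tamed. If $M$ is irrational ruled, then $G$ preserves the class of the ruling, and the action is standard by Proposition~\ref{ruled}. By Theorem~\ref{minimal}, we may therefore assume that $M=M_k$ with $k\geq2$.

Let $\mathcal E$ be the set of exceptional classes of least area. Each of them is represented by a unique embedded $J$-holomorphic sphere \cite[Lemma 1.2]{Pi}, and $G$ permutes these spheres. So any invariant set of pairwise orthogonal classes in $\mathcal E$ can be blown down equivariantly. By Corollary~\ref{blowup}, an exotic action blows down to an exotic action.

\begin{Lemma}\label{small}
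Every action on $M_2$, and every action on a monotone $M_3$, is standard.
\end{Lemma}

\begin{proof}
The exceptional classes of $M_2$ are $E_1$, $E_2$, and $L-E_1-E_2$. The last one is invariant, being the only one that meets the other two. Blow it down if it lies in $\mathcal E$; otherwise blow down $\mathcal E$. Then apply Theorem~\ref{minimal}. On a monotone $M_3$ the spheres of $\mathcal E$ form a hexagon, so Lemma~\ref{toric} or Proposition~\ref{hexagon} applies.
\end{proof}

\begin{Lemma}\label{reduce}
Let $k\geq3$, and let the vector $(\lambda;\delta_1,\ldots,\delta_k)$ be reduced. An exotic action blows down to an exotic action on $(M_j,\omega_{\lambda;\delta_1,\ldots,\delta_j})$ for some $j\geq4$ with $\delta_1=\ldots=\delta_j=\lambda/3$.
\end{Lemma}

\begin{proof}
We recall the description of $\mathcal E$ from \cite{KK}. The class $\frac1{2\pi}[\omega]+\delta_kK$ equals
\begin{multline*}
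(\lambda-\delta_1-\delta_2-\delta_3)L+(\delta_1-\delta_2)(L-E_1)+(\delta_2-\delta_3)(2L-E_1-E_2)\\
+\sum_{i=3}^{k-1}(\delta_i-\delta_{i+1})(-K+E_{i+1}+\ldots+E_k).
\end{multline*}
All the coefficients are non-negative, and each class that appears meets every exceptional class non-negatively. So $\mathcal E$ consists of the exceptional classes that are orthogonal to all the nonzero terms.

Suppose that the first term, or a term of the sum, is nonzero. Then $\mathcal E=\{E_{i+1},\ldots,E_k\}$ for some $i$. Blowing it down truncates the vector, and we continue by induction; by Theorem~\ref{minimal} and Lemma~\ref{small}, at least three of the $\delta_i$ remain.

Suppose that all these terms vanish. If $\delta_2>\delta_3$, then $\mathcal E=\{L-E_1-E_2,E_3,\ldots,E_k\}$, and blowing it down gives $S^2\times S^2$. If $\delta_1>\delta_2=\delta_3$, then $\mathcal E$ consists of the classes $E_i$ and $L-E_1-E_i$ for $i\geq2$. Then $L-E_1$ is a fibre class, and it is invariant because it is proportional to the sum of $\mathcal E$. In both cases the action is standard, by Theorem~\ref{minimal} or Proposition~\ref{ruled}. In the remaining case all the $\delta_i$ equal $\lambda/3$, and $k\geq4$ by Lemma~\ref{small}.
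\end{proof}

We are left with an exotic action on a monotone $M_j$. Here $j\leq8$, and $\mathcal E$ contains every exceptional class. Suppose that $H_2(M_j)^G$ has rank at least two. The classes that are non-negative on $\mathcal E$ form the nef cone of a del Pezzo surface. This cone is polyhedral, lies in the closure of the positive cone, and contains $-K$ in its interior. So its boundary contains a nonzero invariant class $\Omega$, and the classes in $\mathcal E$ that are orthogonal to $\Omega$ form a nonempty invariant set.

If two of them, $E$ and $E'$, intersect, then $(E+E')^2\geq0$. By the light cone lemma, $E+E'$ then has square zero and is proportional to $\Omega$. It is therefore an invariant fibre class, which contradicts Proposition~\ref{ruled}. So these classes are pairwise orthogonal, and we blow them down. The result is again monotone. Repeating this, we reach an exotic action on a monotone $M_j$ for which $H_2(M_j)^G$ has rank one. By Theorem~\ref{minimal} and Lemma~\ref{small}, we still have $j\geq4$.

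Finally, suppose that $g\in G$ acts trivially on $H_2(M_j)$. It preserves every exceptional $J$-holomorphic sphere. The spheres in the classes $E_1$ and $L-E_1-E_2$ each meet three pairwise disjoint exceptional spheres, so $g$ fixes them pointwise. They cross transversally, so $g$ is the identity. Thus $G$ embeds in the group of isometries of $H_2(M_j)$ that fix $K$, which is finite. This proves the second part of Theorem~\ref{main}, and the first part follows from it. \qed

\bigskip

It remains to derive the three consequences in the introduction.

For (1), the group contains a nontrivial Hamiltonian diffeomorphism of finite order. By the theorem of Bai, Shelukhin, Wilkins, and Xu \cite{BSWX}, for every compatible $J$ a nonconstant $J$-holomorphic sphere then passes through every point. For a generic $J$ and a generic point, this gives a simple sphere with $c_1\geq2$. So $M$ is rational or ruled \cite{Mc}. Hamiltonian diffeomorphisms act trivially on homology, so Theorem~\ref{main} applies.

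For (2), Theorem~\ref{minimal} makes $G$ a compact group of automorphisms of some $\mathbb F_{2\ell}$ that preserves a K\"ahler form. Positivity of the area of the negative section gives $\ell<a/b$. After conjugation by an automorphism, $G$ lies in $G_\ell$. The two $G$-invariant K\"ahler forms are cohomologous, so Moser's argument conjugates $G$ into $G_\ell$ symplectically. The maximal tori of the groups $G_\ell$ are pairwise inequivalent toric actions \cite{Ka2}, so none of these groups is conjugate into another.

Statement (3) follows from (2) and the theorem of \cite{KKP} recalled in the introduction.

\end{document}
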